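\documentclass[11pt]{amsart}
\usepackage{palatino}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\PP{{\mathbf P}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}
\def\mm{\overline{\mathcal{M}}}
\def\MM{\overline{\mathbf{M}}}
\def\tC{\widetilde{C}}
\def\Mod{\mathrm{Mod}}
\def\vol{\mathrm{vol}}

\begin{document}
\title{Infinitely many moduli spaces of curves of intermediate type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let us call \emph{cover} of $\cM_{g,n}$ the coarse space of a connected finite \'etale cover of the stack of smooth $n$-pointed complex curves of genus $g$. Covers correspond to conjugacy classes of subgroups of finite index in the pure mapping class group $\Mod_{g,n}$, and every moduli space of curves with level structure in the sense of \cite{DM} is a union of covers. According to a principle going back to Mumford, which is the point of departure of Farkas and Verra in \cite{FV1}, only finitely many moduli spaces of curves of genus $g\geq 3$ with marked points or level structure should fail to be of general type. The evidence includes the results on $\mm_g$ in \cite{HM}, \cite{EH}, \cite{F}, on $\mm_{g,n}$ in \cite{Log}, and on curves with a torsion point in \cite{FL}, \cite{CEFS}. The known exceptions are almost all uniruled, a recent example being $\mm_{16}$, see \cite{FV3}. The others appear to be sporadic: the even spin moduli space of genus $8$ and $\mm_{10,10}$ have Kodaira dimension zero, and $\mm_{11,11}$ has Kodaira dimension $19$, see \cite{FV1}, \cite{BM}. (The universal Jacobians of \cite{FV2} are also of intermediate type, but they are not covers of any $\cM_{g,n}$.)

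In this paper we show that the principle is false. Uniruled covers, covers of Kodaira dimension zero and covers of intermediate Kodaira dimension all occur infinitely often. We then prove a corrected version of the principle, valid for arbitrary covers in genus $g\geq 4$.

Let $\cR_g$ be the moduli space of connected \'etale double covers $\tC\rightarrow C$ of curves of genus $g$. For a subgroup $\Lambda$ of finite index in $\Pi_{g-1}:=\mathrm{Sp}_{2g-2}(\mathbb Z)/\{\pm 1\}$, we denote by $\cR_g(\Lambda)$ the moduli space of such double covers, together with a level $\Lambda$ structure on the Prym variety. It is a cover of $\cM_g$ of degree $(2^{2g}-1)\cdot[\Pi_{g-1}:\Lambda]$.

\begin{theorem}\label{prym}
\noindent
\begin{enumerate}
\item $\cR_3(\Lambda)$ is uniruled for every $\Lambda$.
\item The $9$-dimensional variety $\cR_4(\Lambda)$ is never of general type. It has Kodaira dimension $6$ for all but finitely many $\Lambda$, among them all principal congruence subgroups of level at least $3$. Infinitely many birational types occur.
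\item All but finitely many of the spaces $\cR_g(\Lambda)$ with $g\geq 5$ are of general type.
\end{enumerate}
\end{theorem}

The counterexamples include very classical spaces. For an odd prime $\ell$, let $\cD_{g,\ell}$ be the moduli space of curves of genus $g$ with a connected \'etale Galois cover whose group is dihedral of order $2\ell$.

\begin{corollary}\label{dihedral}
The space $\cD_{3,\ell}$ is uniruled for every $\ell$. If $\ell$ is sufficiently large, then $\kappa(\cD_{4,\ell})=6$, whereas $\cD_{g,\ell}$ is of general type for all $g\geq 5$.
\end{corollary}

With marked points one obtains two further infinite series.

\begin{theorem}\label{cy}
The space $\cM_{3,3}$ has unirational covers of arbitrarily large degree. It also has covers of arbitrarily large degree all of whose plurigenera are equal to $1$.
\end{theorem}

The geometric input for these examples is the description of the fibres of the Prym map due to Verra \cite{Ve} in genus $3$ and to Recillas \cite{Re} in genus $4$. A level structure on the Prym variety leaves these fibres unchanged, no matter how deep it is. Topologically, what distinguishes such level structures is that the Dehn twist along a non-separating curve can act trivially on the homology of the Prym variety. Our main positive result states that in genus at least $4$, an abundance of Dehn twists is the \emph{only} obstruction to a cover being of general type.

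\begin{theorem}\label{twist}
There is an absolute constant $\epsilon>0$ with the following property. Let $\cX\rightarrow \cM_{g,n}$ be a cover of degree $d$, where $g\geq 4$ and $n\geq 0$. If the Dehn twist along a non-separating curve fixes at most $\epsilon d$ of its $d$ sheets, then $\cX$ is of general type.
\end{theorem}

The cover need not be Galois or defined by a congruence subgroup, and nothing is assumed about separating twists or elements of finite order. The examples in genus $4$ show that necessarily $\epsilon<1/255$. As a consequence, the principle holds for the level structures defined by any higher rank representation which detects Dehn twists:

\begin{corollary}\label{lattices}
Let $g\geq 4$, let $\Gamma\subset \Mod_{g,n}$ be a subgroup of finite index, and let $\varrho:\Gamma\rightarrow \Pi$ be a surjection onto a lattice in a connected simple Lie group with trivial centre and real rank at least $2$. If $\mathrm{Ker}(\varrho)$ contains no non-separating Dehn twist, then the cover defined by $\varrho^{-1}(\Lambda)$ is of general type for all but finitely many subgroups $\Lambda\subset \Pi$ of finite index.
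\end{corollary}

The proof of Theorem \ref{twist} has two parts. The first is a count of pluricanonical forms in the tradition of Mumford \cite{Mu} and Tai \cite{T}, made uniform over all covers (Section 3). It reduces the question to the ramification of $\cX$ along finitely many divisorial valuations. The second is a strengthening of the analysis of the singularities of $\mm_g$ by Harris and Mumford \cite{HM}, in which non-separating nodes are counted with only half their usual weight (Section 4). It shows that a single valuation matters, namely the divisor of irreducible nodal curves. The finiteness assertions then follow from the theorem of Stuck and Zimmer \cite{SZ}, used in the manner of \cite{ABB}. For Siegel threefolds a finiteness theorem of this kind is due to Borisov \cite{Bo}.

We do not know whether the principle holds for \emph{all} covers once $g\geq 5$. By Theorem \ref{twist}, in any counterexample a definite proportion of the sheets must be fixed by a Dehn twist.

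\section{Level structures on Prym varieties}

All varieties are defined over $\mathbb C$. The Kodaira dimension $\kappa(X)$, the plurigenera and the canonical volume $\vol(X)$ of a variety $X$ are those of a smooth projective model. We shall use two facts about a dominant map $X\dashrightarrow Y$ with irreducible very general fibre $F$. One always has $\kappa(X)\leq \kappa(F)+\dim(Y)$, and by \cite{Vi},
\begin{equation}\label{additivity}
\kappa(X)=\kappa(F)+\dim(Y)\ \ \mbox{ if $Y$ is of general type.}
\end{equation}

For $[\tC\rightarrow C]\in \cR_g$, we denote by $\iota$ the involution of $\tC$ and by $P:=(1-\iota)J\tC$ the Prym variety, which is principally polarized of dimension $g-1$. Topologically, the double cover $\widetilde{\Sigma}\rightarrow \Sigma$ is defined by a non-zero class $\eta\in H^1(\Sigma,\mathbb Z/2)$, and $\cR_g$ is the cover corresponding to the stabilizer $\Gamma_{\eta}\subset \Mod_g$. An element of $\Gamma_\eta$ lifts to $\widetilde{\Sigma}$, uniquely up to $\iota$. Its action on the anti-invariant homology gives the Prym representation, cf. \cite{Loo},
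$$\varrho:\Gamma_{\eta}\longrightarrow \Pi_{g-1}.$$
This map is surjective. Indeed, $\eta$ is the intersection number with a non-separating simple closed curve $c$. A subsurface $S\subset \Sigma-c$ of genus $g-1$ with one boundary component has two disjoint lifts, and taking the difference of the two lifts identifies $H_1(S,\mathbb Z)$ with $H_1(\widetilde{\Sigma},\mathbb Z)^-$, equivariantly for the mapping class group of $S$.

For $\Lambda\subset \Pi_{g-1}$ of finite index, we define $\cR_g(\Lambda)$ as the cover corresponding to $\varrho^{-1}(\Lambda)$. Writing $\cA_{g-1}(\Lambda):=\mathfrak H_{g-1}/\Lambda$, where $\mathfrak H_{g-1}$ is the Siegel upper half-space, the Prym map $\cR_g\rightarrow \cA_{g-1}$ lifts to a map
$$\mathfrak p_{\Lambda}:\cR_g(\Lambda)\longrightarrow \cA_{g-1}(\Lambda).$$
Over the locus of abelian varieties with automorphism group $\{\pm 1\}$, this is the base change of the Prym map. In particular, for $g\leq 5$, when the Prym map is dominant, the general fibre of $\mathfrak p_{\Lambda}$ does not depend on $\Lambda$.

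A dihedral cover of order $2\ell$ amounts to a double cover together with an anti-invariant line in $H^1(\tC,\mathbb Z/\ell)$. Therefore $\cD_{g,\ell}=\cR_g(\Lambda_\ell)$, where $\Lambda_\ell$ is the stabilizer of a line in $(\mathbb Z/\ell)^{2g-2}$, and Corollary \ref{dihedral} is a special case of Theorem \ref{prym}.

In genus $3$ we need the following form of the main construction of \cite{Ve}.

\begin{proposition}\label{verra}
Let $(A,\Theta)$ be a general principally polarized abelian surface, with $\Theta$ symmetric. A general curve $\tC\in |2\Theta|\cong \PP^3$, endowed with the involution $\iota=-1$, is an \'etale double cover of a curve of genus $3$. Its Prym variety is $(A,\Theta)$, in such a way that $1-\iota:J\tC\rightarrow P$ is the homomorphism induced by the inclusion $\tC\subset A$. A general point of $\cR_3$ arises in this way, and it determines the embedding $\tC\subset P$ up to translation by $P[2]$.
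\end{proposition}

\begin{proof}
The system $|2\Theta|$ is base point free and consists of symmetric curves. Its general member is smooth of genus $5$ and avoids $A[2]$. Let $a:J\tC\rightarrow A$ be induced by the inclusion and let $j:A\rightarrow J\tC$ be its transpose. By the Lefschetz theorem $j$ is injective, and its image is $P$ because $a\circ\iota=-a$. Since $\tC$ has class $2\Theta$, we have $a\circ j=2$. Hence $j$ identifies $(A,\Theta)$ with the principally polarized Prym variety, and $j\circ a=1-\iota$.

The double cover thus determines the embedding up to translation, and the condition $\iota=-1$ leaves only translations by $P[2]$. The resulting map from the $6$-dimensional space of pairs $(A,\tC)$ to $\cR_3$ is therefore generically finite, hence dominant.
\end{proof}

\begin{proposition}\label{fibres}
For every $\Lambda$, the space $\cR_3(\Lambda)$ is uniruled and $\kappa(\cR_4(\Lambda))\leq 6$. If $\cA_3(\Lambda)$ is of general type, then $\kappa(\cR_4(\Lambda))=6$ and $\mathfrak p_{\Lambda}$ is the Iitaka fibration.
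\end{proposition}

\begin{proof}
In genus $3$, the general fibre of $\mathfrak p_\Lambda$ is dominated by $|2\Theta|$.

In genus $4$ we use the trigonal construction \cite{Re}. It gives a birational isomorphism between the space of pairs consisting of a point $[\tC\rightarrow C]\in \cR_4$ and a $\mathfrak g^1_3$ on $C$, and the space of pairs consisting of a curve $X$ of genus $3$ and a $\mathfrak g^1_4$ on $X$. Under this isomorphism $P\cong JX$. A general curve of genus $4$ has two trigonal pencils, while a general line bundle of degree $4$ on $X$ is a pencil. So the fibre $F$ of the Prym map over a very general $JX$ is birational to the quotient of $\mathrm{Pic}^4(X)$ by a birational involution. Such an involution is biregular, and since $\mathrm{End}(JX)=\mathbb Z$, it is either a translation or of the form $x\mapsto b-x$. (It is in fact the latter, so that $F$ is the Kummer threefold, cf. \cite{Do}.) In both cases the quotient has at worst singularities of type $\frac12(1,1,1)$, which are canonical, and its canonical class is torsion. Hence $\kappa(F)=0$, and the assertions follow from (\ref{additivity}) and the inequality preceding it.
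\end{proof}

Since $\cA_3(\Lambda)$ is of general type for the principal congruence subgroups of level at least $3$, see \cite{Hu}, this already disproves the principle.

\begin{remark}\label{wirtinger}
The two lifts of the curve $c$ above are homologous in $\widetilde{\Sigma}$, so their class is $\iota$-invariant. The Dehn twist along $c$ therefore lies in $\mathrm{Ker}(\varrho)$ and fixes every sheet of $\cR_g(\Lambda)$ lying over $\eta$. These make up a proportion $1/(2^{2g}-1)$ of all sheets. For $g=4$ this gives the bound $\epsilon<1/255$ stated in the introduction.
\end{remark}

\section{Covers of $\cM_{3,3}$ of Calabi-Yau type}

In this section we prove Theorem \ref{cy}. We fix an integer $m\geq 1$ and a subgroup $\Lambda\subset \Pi_2$ of finite index. Let $\cX_m(\Lambda)$ be the moduli space of the following data: a point $[\tC\rightarrow C]$ of $\cR_3(\Lambda)$, points $x_1,x_2,x_3\in \tC$ with distinct images in $C$, and a point $y\in P$ such that
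$$my=(1-\iota)\bigl(x_1-\iota (x_1)\bigr).$$
The corresponding stack is finite and \'etale over the stack of $3$-pointed curves of genus $3$, of degree $63\cdot 4\cdot m^4\cdot [\Pi_2:\Lambda]$. We denote by $\cU(\Lambda)$ the coarse moduli space of points of $\cA_2(\Lambda)$ together with three points on the abelian surface.

\begin{proposition}\label{kuga}
For every $m\geq 1$, the space $\cX_m(\Lambda)$ is irreducible and birational to $\cU(\Lambda)$.
\end{proposition}

\begin{proof}
We map a point of $\cX_m(\Lambda)$ to $(P,y,u_2,u_3)$, where $u_i:=(1-\iota)(x_i-x_1)$. In terms of an embedding $\tC\subset P$ as in Proposition \ref{verra}, we have $my=2x_1$ and $u_i=x_i-x_1$.

Conversely, given a general point $(A,y,u_2,u_3)\in \cU(\Lambda)$, we choose $x_1\in A$ with $2x_1=my$, set $x_i:=x_1+u_i$, and let $\tC$ be the unique curve in $|2\Theta|$ through $x_1,x_2,x_3$. A different choice of $x_1$ translates the whole configuration by a point of $A[2]$ and gives the same point of $\cX_m(\Lambda)$. By Proposition \ref{verra}, the two constructions are inverse to each other over a dense open subset of $\cM_{3,3}$.
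\end{proof}

Let $\Gamma_0(2)\subset \mathrm{Sp}_4(\mathbb Z)$ be the group of matrices whose lower left block is even, and let $\Lambda_0$ be its image in $\Pi_2$. We compute the plurigenera of $\cU(\Lambda_0)$ using the relation between pluricanonical forms on Kuga varieties and Siegel modular forms, cf. \cite{Ma}.

\begin{proposition}\label{plurigenera}
All plurigenera of $\cU(\Lambda_0)$ are equal to $1$.
\end{proposition}

\begin{proof}
Let $\chi$ be the product of the squares of the six even theta constants $\theta\bigl[{a\atop b}\bigr]$ with $a\neq 0$. It is a cusp form of weight $6$ for $\Gamma_0(2)$, see \cite{AI}. Each even theta constant vanishes simply, along a single orbit of translates of the locus $H:=\{\tau_{12}=0\}$ under the principal congruence subgroup of level $2$. The one vanishing along $H$ has $a=(1,1)$, and $\Gamma_0(2)$ permutes the six characteristics transitively. The divisor of $\chi$ is thus twice the $\Gamma_0(2)$-orbit of $H$.

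The variety $\cU(\Lambda_0)$ is a quotient of $\mathfrak H_2\times (\mathbb C^2)^3$. Let $\Omega$ be the wedge product of the differentials of the nine coordinates. Then $\chi\,\Omega$ is invariant, and it is square integrable on the quotient because the Petersson norm of $\chi$ is finite. It therefore extends to any smooth projective model, and all plurigenera are at least $1$.

Conversely, a non-zero $k$-canonical form on a smooth projective model pulls back to $f(\tau)\,\Omega^{\otimes k}$, where $f$ is a modular form of weight $6k$ for $\Gamma_0(2)$. Consider a boundary component of corank one and width $w$, with local parameter $q=\exp(2\pi i\tau_{22}/w)$ in suitable coordinates. On the semi-abelian family over $q=0$, the form $\Omega$ has a simple pole. Hence $f$ is divisible by $q^k$.

We now write $f=\tau_{12}^j\, f_j(\tau_{11},\tau_{22})+O(\tau_{12}^{j+1})$, with $f_j\neq 0$. As a function of $\tau_{22}$, the coefficient $f_j$ is an elliptic modular form of weight $6k+j$ for the group $\Gamma_0(2)\subset \mathrm{SL}_2(\mathbb Z)$ of index $3$. The two cusps of this group have the same widths as the corresponding boundary components, so $f_j$ vanishes to order at least $k$ at each of them. The valence formula gives $(6k+j)/4\geq 2k$, that is, $j\geq 2k$. Thus $f/\chi^k$ is a holomorphic $\Gamma_0(2)$-invariant function on $\mathfrak H_2$, and it is constant by the Koecher principle.
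\end{proof}

\noindent \emph{Proof of Theorem \ref{cy}.} The space $\cU(\Pi_2)$ is dominated by the unirational variety $\cM_{2,6}$, by associating to three pairs of points $(p_i,q_i)$ on a curve of genus $2$ the classes $p_i+q_i-K$. Hence the covers $\cX_m(\Pi_2)$ are unirational for all $m$. By Propositions \ref{kuga} and \ref{plurigenera}, the covers $\cX_m(\Lambda_0)$ have all plurigenera equal to $1$.
\hfill $\Box$

\section{Pluricanonical forms on finite covers}

Let $Y$ be a normal projective variety and $B$ a $\mathbb Q$-divisor, not necessarily effective, such that $K_Y+B$ is $\mathbb Q$-Cartier. For a divisorial valuation $v$ of $\mathbb C(Y)$, we denote by $a(v)$ its \emph{log discrepancy} with respect to $(Y,B)$. Thus $a(v)=1-b$ if $v$ is a prime divisor on $Y$ having coefficient $b$ in $B$. If $U\subset Y$ is a smooth dense open set, a small loop around $v$ determines a conjugacy class $\gamma_v$ in $\pi_1(U)$. The ramification indices over $v$ of a finite \'etale cover of $U$ are the lengths of the cycles of $\gamma_v$ on the set of sheets.

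\begin{proposition}\label{criterion}
Suppose that $K_Y+B$ is big and that $a(v)>0$ for all $v$. Then there are only finitely many valuations $v_1,\ldots,v_r$ with $a(v_i)<1$, and there exist constants $\epsilon,c>0$ with the following property. Let $X\rightarrow U$ be a connected finite \'etale cover of degree $d$ such that, for each $i$, at most $\epsilon d$ sheets lie in cycles of $\gamma_{v_i}$ of length less than $1/a(v_i)$. Then $X$ is of general type and $\vol(X)\geq cd$.
\end{proposition}

\begin{proof}
By \cite{KM} Proposition 2.36, there is a log resolution on which the positive part of the crepant transform of $B$ has smooth support. This property is preserved under further smooth blow-ups. We pass to such a resolution, shrink $U$, and discard the negative part of the boundary. We may thus assume that $Y$ is smooth, that $Y-U$ is a simple normal crossing divisor, and that
$$B=\sum_{i=1}^r \bigl(1-a(v_i)\bigr)E_i,$$
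where the $E_i$ are \emph{disjoint} components of $Y-U$. The class $L:=K_Y+B$ is still big, and $a(v)\geq 1$ for every valuation other than the $v_i=\mathrm{ord}_{E_i}$.

Let $\pi:\overline{X}\rightarrow Y$ be the normalization of $Y$ in $X$. Over a small polydisc, each connected component of $\overline X$ is a quotient of a Kummer cover, so the inverse image in it of a coordinate hyperplane is irreducible. It follows that the irreducible components of $\pi^{-1}(E_i)$ are disjoint. Let $F_i$ be the part of $\pi^*E_i$ supported on the components with ramification index less than $1/a(v_i)$. It is a Cartier divisor which coincides with $\pi^*E_i$ near its support, and $\pi_*F_i=d_iE_i$, with $d_i\leq \epsilon d$.

For $m$ sufficiently divisible, a section $s$ of $m\pi^*L$ can be regarded as a rational $m$-canonical form on $\overline X$. If $w$ is a divisorial valuation of $\mathbb C(X)$ with ramification index $e$ over the valuation $v$ of $\mathbb C(Y)$, the order of this form along $w$ equals
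$$w(s)+m\bigl(e\cdot a(v)-1\bigr).$$
The second term is non-negative unless $w$ is a component of some $F_i$. Therefore every section of $m(\pi^*L-\sum_i F_i)$ gives a regular form on a resolution of $\overline X$. Furthermore,
$$h^0\Bigl(\overline X,\ m\bigl(\pi^*L-\sum_i F_i\bigr)\Bigr)\geq h^0(\overline X,m\pi^*L)-\sum_{i=1}^r\sum_{j=0}^{m-1}h^0\bigl(F_i,\pi^*(mL-jE_i)\bigr).$$

We choose ample divisors $H_1,H_2$ on $Y$ such that $H_1-L$ is ample, while $H_2$ and all $H_2+E_i$ are base point free. Set $H:=H_1+H_2$. Then $m(H-L)+jE_i$ is base point free for $0\leq j\leq m$, so each term of the double sum is at most $h^0(F_i,m\pi^*H)$. Putting $N:=\dim(Y)$ and letting $m$ tend to infinity, we find
$$\vol(X)\geq d\cdot \vol(L)-N\sum_{i=1}^r d_i\, H^{N-1}\cdot E_i\geq d\Bigl(\vol(L)-\epsilon N\sum_{i=1}^r H^{N-1}\cdot E_i\Bigr).$$
The expression in parentheses is independent of $X$, and it is positive for small $\epsilon$.
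\end{proof}

In the rest of this section, $\Pi$ is a lattice in a connected simple Lie group with trivial centre and real rank at least $2$, for instance $\Pi=\Pi_h$ with $h\geq 2$. The following consequence of \cite{SZ} is known, cf. \cite{ABB}.

\begin{lemma}\label{sz}
Let $\gamma\in \Pi-\{1\}$ and $\epsilon>0$. There are only finitely many subgroups $\Lambda\subset \Pi$ of finite index such that $\gamma$ fixes more than $\epsilon\cdot [\Pi:\Lambda]$ elements of $\Pi/\Lambda$.
\end{lemma}

\begin{proof}
By \cite{SZ} Corollary 4.4, an ergodic probability measure preserving action of $\Pi$ is either essentially free or supported on a finite orbit. Every conjugation invariant probability measure $\mu$ on the compact space of subgroups of $\Pi$ is the distribution of the stabilizers of a measure preserving action \cite{AGV}. So $\mu$-almost every subgroup is trivial or of finite index.

Suppose there are infinitely many subgroups as in the statement. Since $\Pi$ is finitely generated, their indices tend to infinity. Let $\mu$ be a weak limit of the uniform measures on their conjugacy classes. The subgroups containing $\gamma$ form an open and closed set, of measure at least $\epsilon$. On the other hand, a subgroup $\Lambda'$ of finite index is finitely generated, so the set of subgroups containing $\Lambda'$ is open and closed as well. It consists of subgroups of bounded index, hence it has measure zero. Thus $\mu$ is concentrated on the trivial subgroup, a contradiction.
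\end{proof}

\begin{proposition}\label{oneall}
Let $U$ be a smooth variety and $\varrho:\pi_1(U)\rightarrow \Pi$ a surjection. For $\Lambda\subset \Pi$ of finite index, let $U(\Lambda)\rightarrow U$ be the corresponding cover. If one of the varieties $U(\Lambda)$ is of general type, then all but finitely many of them are, and their volumes are unbounded.
\end{proposition}

\begin{proof}
We may assume that $U(\Lambda')$ is of general type for a normal subgroup $\Lambda'$. Set $G:=\Pi/\Lambda'$, choose a smooth projective $G$-equivariant compactification $Y'$ of $U(\Lambda')$, and let $p:Y'\rightarrow Y:=Y'/G$ be the quotient map. Write $K_{Y'}=p^*(K_Y+B)$. The ramification index $e(v)$ of $p$ over a valuation $v$ is the order of $\varrho(\gamma_v)$ in $G$. Since $Y'$ is smooth, $e(v)\cdot a(v)\geq 1$. In particular, $(Y,B)$ satisfies the assumptions of Proposition \ref{criterion}.

If $1\leq e<1/a(v_i)$, then $e<e(v_i)$, and so $\varrho(\gamma_{v_i})^e\neq 1$. A sheet lying in a cycle of length $e$ is fixed by this element. We conclude by applying Lemma \ref{sz} to these finitely many elements of $\Pi$.
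\end{proof}

\noindent \emph{Proof of Theorem \ref{prym}.} Part (1) is contained in Proposition \ref{fibres}. For (2), we apply Proposition \ref{oneall} to the open subset of $\cA_3$ where the automorphism group is $\{\pm 1\}$. Together with \cite{Hu}, it shows that all but finitely many of the varieties $\cA_3(\Lambda)$ are of general type and that they represent infinitely many birational types. By Proposition \ref{fibres} they are the bases of the Iitaka fibrations of the spaces $\cR_4(\Lambda)$, which proves (2).

Since $\mm_g$ is of general type for $g\geq 24$, see \cite{HM}, \cite{EH}, it suffices to prove (3) for a fixed $g\geq 5$. By Proposition \ref{oneall}, applied to the part of $\cR_g$ lying over curves without automorphisms, we need only find one $\Lambda$ for which $\cR_g(\Lambda)$ is of general type. We take a principal congruence subgroup of level so large that every subvariety of $\cA_{g-1}(\Lambda)$ is of general type, see \cite{Br}. For $g\geq 6$ the Prym map is generically finite onto its image \cite{Be}, and we are done. For $g=5$ it is dominant, and its general fibre is birational to a double cover of the Fano surface of lines of a smooth cubic threefold \cite{Do}. This is a surface of general type, and we apply (\ref{additivity}).
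\hfill $\Box$

\section{Dehn twists and the Kodaira dimension of covers of $\cM_{g,n}$}

We turn to Theorem \ref{twist} and assume from now on that $g\geq 4$. Let $\phi:\MM_{g,n}\rightarrow \MM_g$ be the forgetful morphism between the stacks of stable curves, and let $\delta_0,\ldots,\delta_{[g/2]}$ be the boundary divisors of $\MM_g$. Then $\phi^*(\delta_0)$ is the irreducible divisor $\Delta_{\mathrm{irr}}$ of curves with a non-separating node. We set
$$\mathbf B:=\phi^*\Bigl(\frac12\,\delta_0-3\sum_{i\geq 1}\delta_i\Bigr),$$
and let $B$ be the $\mathbb Q$-divisor on the coarse space $\mm_{g,n}$ such that $K_{\mm_{g,n}}+B$ pulls back to $K_{\MM_{g,n}}+\mathbf B$. We shall apply Proposition \ref{criterion} to the pair $(\mm_{g,n},B)$.

\begin{lemma}\label{big}
The class $K_{\mm_{g,n}}+B$ is big.
\end{lemma}

\begin{proof}
For $n=0$ this class equals $13\lambda-\frac32\delta_0-5\sum_{i\geq 1}\delta_i$. There is an effective $\mathbb Q$-divisor
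$$D\equiv s\lambda-\delta_0-\sum_{i\geq 1} b_i\delta_i,\ \ \mbox{ with } \ s\leq \frac{17}{2}\ \mbox{ and }\ b_i\geq b_1=12-s\geq \frac72,$$
namely a multiple of the Brill-Noether divisor of pencils for odd $g$, and of the Petri divisor of pencils for even $g$, see \cite{EH} Theorems 1 and 2. Subtracting $\frac32D$ from our class leaves at least $\frac14\lambda$, plus an effective boundary class. Since $\lambda$ is big, this settles the case $n=0$.

In general one has to add $\omega_\phi$ to the pull-back of this big class. Up to an effective boundary divisor, $\omega_\phi$ is the sum of the pull-backs of the relative dualizing sheaf of the universal curve under the $n$ maps $\MM_{g,n}\rightarrow \MM_{g,1}$. This sum is nef and big on the general fibre of $\phi$, which finishes the proof.
\end{proof}

\begin{proposition}\label{discrepancy}
With respect to $(\mm_{g,n},B)$, the divisor $\Delta_{\mathrm{irr}}$ has log discrepancy $1/2$, and every other divisorial valuation has log discrepancy at least $1$.
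\end{proposition}

We first treat the case $n=0$, starting with a lower bound for $a(v)$. Recall that if an automorphism of finite order of a vector space has eigenvalues $\exp(2\pi i\alpha_j)$, with $0\leq \alpha_j<1$, then its \emph{age} is $\sum_j \alpha_j$.

We realize $v$ as a divisor on a smooth model over $\mm_g$ and consider a small polydisc around a general point of this divisor, on which it has equation $s=0$. Let $[X]\in \mm_g$ be the image of this point. After a base change $s=u^r$ of minimal degree, the map from the polydisc lifts to the Kuranishi space of $X$, and $u\mapsto \exp(2\pi i/r)u$ corresponds to an automorphism $\sigma$ of $X$ of order $r$. For a function $t$ on the Kuranishi space we put $w(t):=\frac1r\mathrm{ord}_u(t)$. If $\sigma^*t=\exp(2\pi i\alpha)\,t$, then $w(t)\equiv \alpha$ modulo $\mathbb Z$. Denoting by $J$ the Jacobian of the lift, we have for any system of coordinates $t_1,\ldots,t_{3g-3}$ that
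\begin{equation}\label{jacobian}
a(v)=\frac{1+\mathrm{ord}_u(J)}{r}-w(\mathbf B)\geq \sum_j w(t_j)-w(\mathbf B).
\end{equation}

We use the standard linear coordinates. They consist of a smoothing parameter $q$ for each node, and a basis of
$$Q:=\bigoplus_Y H^0\bigl(Y,K_Y^{\otimes 2}(D_Y)\bigr).$$
Here $Y$ runs over the components of the normalization of $X$ and $D_Y\subset Y$ is the set of \emph{branches}, that is, of points lying over nodes. Let $O$ be a $\sigma$-orbit consisting of $m_O$ nodes. Their parameters have a common value $w(q)=\omega_O$, which is positive because the centre of the polydisc is general. The span of these parameters has a basis of eigenvectors whose values are at least $\omega_O$ and differ pairwise by non-zero multiples of $1/m_O$. These values add up to at least $m_O\omega_O+(m_O-1)/2$. Therefore (\ref{jacobian}) gives
\begin{equation}\label{age}
a(v)\geq \mathrm{age}(\sigma|Q)+\sum_O\Bigl(\frac{m_O-1}{2}+c_O\, m_O\,\omega_O\Bigr),
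\end{equation}
where $c_O=1/2$ for non-separating and $c_O=4$ for separating nodes.

We record two rules for the numbers $\omega_O$. If $\sigma$ fixes both branches of a node and acts on their cotangent lines with rotation numbers $\theta,\theta'\in [0,1)$, then $\omega_O\equiv \theta+\theta'$ modulo $\mathbb Z$. If $\sigma$ exchanges two nodes, or the two branches of one node, and $\sigma^2$ is the identity on the components involved, then $\sigma^{m_O}$ fixes $q$, so that $m_O\omega_O\geq 1$.

\begin{lemma}\label{reidtai}
If $\sigma\neq \mathrm{Id}$, the right-hand side of \emph{(\ref{age})} is at least $1$.
\end{lemma}

\begin{proof}
Assume it is less than $1$. Then $\sigma$ fixes all nodes, with the possible exception of one \emph{exchanged pair}, which contributes more than $1/2$. In particular, the orbits of branches have length $1$, $2$ or $4$.

We use the following result from \cite{HM} \S 1. A non-trivial automorphism of a smooth curve $Y$ of genus at least $2$ has age at least $1$ on $H^0(Y,K_Y^{\otimes 2})$, unless it is an involution and $g(Y)\leq 3$. In particular, $X$ is singular.

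\vskip 3pt
\noindent \emph{Step 1: $\sigma$ preserves every component.} Suppose $Y$ lies in an orbit of $m\geq 2$ components, whose images in $X$ have union $Z$. Set $e:=3g(Y)-3+\#(D_Y)$. This orbit contributes at least $e(m-1)/2$ to the age. A fixed node with a branch on $Y$ has its other branch on $\sigma(Y)$, and it can exist only if $m=2$. If $m\geq 3$, then $e=0$, and $Z$ carries at least $9$ branches, all belonging to the exchanged pair. This is absurd.

Hence $m=2$ and $e\leq 1$. If $X=Z$, then $g\leq 3$. So $Z$ is joined to the rest of $X$, necessarily by the exchanged pair, and then $e=0$. Thus $Y$ is a rational curve with three branches, two of which belong to fixed nodes joining it to $\sigma(Y)$. Then $\sigma^2$ is the identity on $Z$ and each of these two nodes contributes at least $1/2$, a contradiction.

\vskip 3pt
We now write $\alpha(Y)$ for the age of $\sigma$ on $H^0(Y,K_Y^{\otimes 2}(D_Y))$. We denote by $f$ the number of fixed branches on $Y$, and by $k$ the number of orbits of length $2$ in $D_Y$.

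\vskip 3pt
\noindent \emph{Step 2: Components on which $\sigma$ has order at least $3$.} Such a component $Y$ has genus at most $1$. Suppose $D_Y$ contains an orbit of length $4$. Then there is an exchanged pair. If $Y$ is rational, the form $dz^2/(z^4-1)$ has eigenvalue $-1$. If $Y$ is elliptic, the residues along the orbit give three distinct eigenvalues having the same fourth power. In both cases $\alpha(Y)\geq 1/2$, a contradiction.

Thus all orbits in $D_Y$ have length at most $2$, which excludes rational components and translations. So $Y$ is elliptic, and $\sigma^*dz=\exp(2\pi i\theta)dz$ with $\theta\in\{\frac16,\frac14,\frac13,\frac23,\frac34,\frac56\}$. Taking residues, and denoting fractional parts by braces, we find
$$\alpha(Y)=\{2\theta\}+(f+k-1)\,\theta+k\Bigl\{\theta+\frac12\Bigr\}.$$
If $k\geq 1$, then $\sigma$ has even order on $Y$, and $\alpha(Y)<1$ forces $\theta=3/4$, $k=1$ and $f=0$. In that case $\alpha(Y)=3/4$, so there is no exchanged pair, the two branches are glued to each other, and $g=2$. Hence $k=0$. Since automorphisms of order $6$ and $4$ have one and two fixed points respectively, the remaining possibilities are
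$$f=1,\ \ \alpha(Y)=\{2\theta\}\ \ \ \mbox{ and }\ \ \ f=2,\ \ \theta=\frac14,\ \ \alpha(Y)=\frac34.$$

It follows that the branches of an exchanged pair lie on components where $\sigma^2$ is the identity. Such a pair contributes at least $\frac12+\frac12$. Therefore \emph{all} nodes are fixed.

\vskip 3pt
\noindent \emph{Step 3: Components on which $\sigma$ has order $2$.} Each of the $k$ orbits of length $2$ is now glued to a node, which contributes at least $1/2$. We set $\beta(Y):=\alpha(Y)+k/2$, and we also write $\beta(Y):=\alpha(Y)$ for the components of Step 2. If $h$ is the genus of $Y/\sigma$, the anti-invariant part of $H^0(Y,K_Y^{\otimes 2}(D_Y))$ has dimension $g(Y)+h-2+f+k$. Hence
$$2\beta(Y)=g(Y)+h+2k+f-2\leq 1.$$
If $f=0$, then $g=g(Y)+k\leq 3$. If $f\geq 3$, then $Y$ is rational with three fixed points. Both are impossible. If $f=2$, then by stability $Y$ is elliptic, $k=0$ and $\beta(Y)=1/2$. If $f=1$, the image of $Y$ in $X$ has arithmetic genus $g(Y)+k\in\{1,2\}$, and $\beta(Y)=1/2$ when this genus is $2$. The rotation number at a fixed branch is always $\theta=1/2$.

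\vskip 3pt
\noindent \emph{Step 4: Conclusion.} By Steps 2 and 3, a component on which $\sigma$ is not the identity is one of the following:
\begin{itemize}
\item a \emph{tail} ($f=1$) of arithmetic genus $1$ or $2$, with $\beta(Y)+4\theta\geq 1$;
\item an elliptic \emph{bridge} ($f=2$), with $\theta\in\{\frac14,\frac12\}$ and $\beta(Y)+\theta=1$.
\end{itemize}
Bridges and tails of genus $2$ have $\beta(Y)\geq 1/2$, so at most one such component occurs. If $\sigma$ is non-trivial on every component, it follows that $g\leq 3$.

Hence some tail or bridge $Y$ meets a component on which $\sigma$ is the identity. At that node $\omega_O\geq \theta$. If the node is separating, the right-hand side of (\ref{age}) is at least $\beta(Y)+4\theta\geq 1$. Otherwise $Y$ is a bridge and both its nodes are non-separating. The component across the second node is then neither a tail nor another bridge, so $\sigma$ is the identity on it too. The right-hand side of (\ref{age}) is at least $\beta(Y)+\frac{\theta}{2}+\frac{\theta}{2}=1$, which is the final contradiction.
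\end{proof}

\noindent \emph{Proof of Proposition \ref{discrepancy}.} It is clear that $a(\Delta_{\mathrm{irr}})=1/2$. Let $n=0$. By Lemma \ref{reidtai} we may assume that $\sigma=\mathrm{Id}$, that is, $r=1$. The integer $A:=1+\mathrm{ord}_u(J)$ satisfies $A\geq w(\delta_0)$, because $\delta_0$ has normal crossings on the Kuranishi space. Hence
\begin{equation}\label{half}
a(v)\geq A-\frac12 w(\delta_0)\geq \frac A2.
\end{equation}
If $a(v)<1$, then $A=w(\delta_0)=1$. The lift is then \'etale, and $v$ is the divisor $\Delta_{\mathrm{irr}}$.

Now let $n>0$. If $v$ is trivial on $\mathbb C(\cM_g)$, then at the generic point of its centre $\mm_{g,n}$ is smooth and $B=0$, so $a(v)\geq 1$. Otherwise $v$ restricts to $e\cdot v_0$, where $v_0$ is a divisorial valuation and $e\geq 1$. Denote by $\delta$ the total boundary of either stack and by $a_\delta$ the log discrepancy with respect to $\delta$. Since $\phi$ is log smooth, a local generator of $K_{\MM_{g,n}}+\delta$ is the wedge product of a logarithmic $n$-form with the pull-back of a generator of $K_{\MM_g}+\delta$. Logarithmic forms pull back to logarithmic forms, hence $a_\delta(v)\geq e\cdot a_\delta(v_0)$. Using that $\delta\geq \phi^*\delta$, we obtain
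$$a(v)=a_\delta(v)+v(\delta-\mathbf B)\geq e\cdot a(v_0).$$
We are left with the case when $v_0$ is the divisor $\delta_0$. Over its generic point there are no automorphisms and $\phi^*(\delta_0)$ is a reduced normal crossing divisor, so the argument in (\ref{half}) applies again.
\hfill $\Box$

\vskip 5pt

\noindent \emph{Proof of Theorem \ref{twist}.} By \cite{HM}, \cite{EH} and \cite{Log}, the space $\mm_{g,n}$ is of general type for all but finitely many pairs $(g,n)$ with $g\geq 4$, and in that case so are all its covers. It thus suffices to find $\epsilon$ for a fixed pair $(g,n)$. We apply Proposition \ref{criterion} to $(\mm_{g,n},B)$, taking for $U$ the locus of smooth pointed curves without automorphisms. Its assumptions hold by Lemma \ref{big} and Proposition \ref{discrepancy}. The only valuation with log discrepancy less than $1$ is $\Delta_{\mathrm{irr}}$. A loop around it is a non-separating Dehn twist, and the cycles of length less than $1/a(\Delta_{\mathrm{irr}})=2$ are precisely its fixed sheets.
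\hfill $\Box$

\vskip 5pt

\noindent \emph{Proof of Corollary \ref{lattices}.} Let $T$ be a non-separating Dehn twist and let $h_1,\ldots,h_N$ be representatives for $\Mod_{g,n}/\Gamma$. Set $T_i:=h_i^{-1}Th_i$. If $T_i\notin \Gamma$, then $T$ fixes no sheet over $h_i\Gamma$. If $T_i\in \Gamma$, the sheets over $h_i\Gamma$ fixed by $T$ correspond to the fixed points of $\varrho(T_i)\neq 1$ on $\Pi/\Lambda$. By Lemma \ref{sz}, their proportion is at most $\epsilon$ for all but finitely many $\Lambda$, and Theorem \ref{twist} applies.
\hfill $\Box$

\begin{thebibliography}{CEFS}

\bibitem[ABB]{ABB} M. Ab\'ert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault and I. Samet, \emph{On the growth of $L^2$-invariants for sequences of lattices in Lie groups}, Annals of Math. \textbf{185} (2017), 711--790.

\bibitem[AGV]{AGV} M. Ab\'ert, Y. Glasner and B. Vir\'ag, \emph{Kesten's theorem for invariant random subgroups}, Duke Math. J. \textbf{163} (2014), 465--488.

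\bibitem[AI]{AI} H. Aoki and T. Ibukiyama, \emph{Simple graded rings of Siegel modular forms, differential operators and Borcherds products}, Internat. J. Math. \textbf{16} (2005), 249--279.

\bibitem[BM]{BM} I. Barros and S. Mullane, \emph{Two moduli spaces of Calabi-Yau type}, Int. Math. Res. Not. (2021), 15833--15849.

\bibitem[Be]{Be} A. Beauville, \emph{Prym varieties: a survey}, Proc. Sympos. Pure Math. \textbf{49}, Part 1 (1989), 607--620.

\bibitem[Bo]{Bo} L. Borisov, \emph{A finiteness theorem for subgroups of $\mathrm{Sp}(4,\mathbb Z)$}, J. Math. Sci. \textbf{94} (1999), 1073--1099.

\bibitem[Br]{Br} Y. Brunebarbe, \emph{A strong hyperbolicity property of locally symmetric varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020), 1545--1560.

\bibitem[CEFS]{CEFS} A. Chiodo, D. Eisenbud, G. Farkas and F.-O. Schreyer, \emph{Syzygies of torsion bundles and the geometry of the level $\ell$ modular variety over $\mm_g$}, Inventiones Math. \textbf{194} (2013), 73--118.

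\bibitem[DM]{DM} P. Deligne and D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES \textbf{36} (1969), 75--109.

\bibitem[Do]{Do} R. Donagi, \emph{The fibers of the Prym map}, Contemporary Math. \textbf{136} (1992), 55--125.

\bibitem[EH]{EH} D. Eisenbud and J. Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\geq 23$}, Inventiones Math. \textbf{90} (1987), 359--387.

\bibitem[F]{F} G. Farkas, \emph{Non-abelian Brill-Noether divisors and the Kodaira dimension of $\mm_{19}$ and $\mm_{20}$}, arXiv:2612.45211.

\bibitem[FL]{FL} G. Farkas and K. Ludwig, \emph{The Kodaira dimension of the moduli space of Prym varieties}, J. Eur. Math. Soc. \textbf{12} (2010), 755--795.

\bibitem[FV1]{FV1} G. Farkas and A. Verra, \emph{The intermediate type of certain moduli spaces of curves}, arXiv preprint (2009).

\bibitem[FV2]{FV2} G. Farkas and A. Verra, \emph{The classification of universal Jacobians over the moduli space of curves}, Comment. Math. Helv. \textbf{88} (2013), 587--611.

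\bibitem[FV3]{FV3} G. Farkas and A. Verra, \emph{The moduli space of curves of genus $16$ is uniruled}, arXiv:2610.12364.

\bibitem[HM]{HM} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Inventiones Math. \textbf{67} (1982), 23--88.

\bibitem[Hu]{Hu} K. Hulek, \emph{Nef divisors on moduli spaces of abelian varieties}, in: Complex analysis and algebraic geometry, de Gruyter (2000), 255--274.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press (1998).

\bibitem[Log]{Log} A. Logan, \emph{The Kodaira dimension of moduli spaces of curves with marked points}, American J. Math. \textbf{125} (2003), 105--138.

\bibitem[Loo]{Loo} E. Looijenga, \emph{Prym representations of mapping class groups}, Geom. Dedicata \textbf{64} (1997), 69--83.

\bibitem[Ma]{Ma} S. Ma, \emph{Universal abelian variety and Siegel modular forms}, Algebra \& Number Theory \textbf{15} (2021), 2089--2122.

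\bibitem[Mu]{Mu} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Inventiones Math. \textbf{42} (1977), 239--272.

\bibitem[Re]{Re} S. Recillas, \emph{Jacobians of curves with $g^1_4$'s are the Prym's of trigonal curves}, Bol. Soc. Mat. Mexicana \textbf{19} (1974), 9--13.

\bibitem[SZ]{SZ} G. Stuck and R. Zimmer, \emph{Stabilizers for ergodic actions of higher rank semisimple groups}, Annals of Math. \textbf{139} (1994), 723--747.

\bibitem[T]{T} Y.-S. Tai, \emph{On the Kodaira dimension of the moduli space of abelian varieties}, Inventiones Math. \textbf{68} (1982), 425--439.

\bibitem[Ve]{Ve} A. Verra, \emph{The fibre of the Prym map in genus three}, Math. Annalen \textbf{276} (1987), 433--448.

\bibitem[Vi]{Vi} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. \textbf{1} (1983), 329--353.

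\end{thebibliography}

\end{document}
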